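\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Quat}{\mathbb{H}}
\newcommand{\HQ}{\mathbf{H}_{\mathbb H}}
\newcommand{\HO}{\mathbf{H}_{\mathbb O}}
\newcommand{\g}{\mathfrak g}
\newcommand{\f}{\mathfrak f}
\newcommand{\w}{\mathfrak w}
\newcommand{\norm}[1]{\left\vert #1 \right\vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[H\"older equivalence: lower and upper bounds]{H\"older equivalence for H\"ormander vector fields and for the quaternionic Heisenberg groups}
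\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C17, Secondary 22E25, 32V40, 17B56}
\keywords{Carnot group, CR manifold, H\"older equivalence, H\"ormander vector fields, Quaternionic Heisenberg group}

\begin{document}

\begin{abstract}
Gromov's H\"older equivalence problem asks for the best exponent $\alpha$ of a H\"older homeomorphism from a Euclidean open set onto an open subset of a sub-Riemannian manifold. There are two classical estimates: $\alpha\geq 1/s$ in step $s$, and an upper bound in terms of Lie algebra cohomology.

We prove that the first is never sharp. For every system of H\"ormander vector fields, and at every point of step $s\geq 2$, regular or singular, one has $\alpha>1/s$.

We then prove that the second fails to be sharp for all quaternionic Heisenberg groups and for the octonionic one. In dimension $4n+3$ we lower the quaternionic bound from $(n+1)/(n+2)$ to $(2n+3)/(2n+6)$, and we lower the octonionic bound from $13/20$ to $5/8$. The obstruction comes from complex subalgebras of the complexified Lie algebra. It applies to every Carnot group, and has a version for CR manifolds.
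\end{abstract}


\maketitle

\section{Introduction}

\subsection{H\"ormander vector fields and H\"older equivalence}
Let $M$ be a connected smooth $N$-manifold. Let $X_1,\ldots,X_r$ be smooth vector fields whose iterated brackets of length at most $s$ span every tangent space, and let $d$ be their Carnot--Carath\'eodory distance. If $\norm{x-y}$ denotes a Riemannian distance, then on compact sets
$$\norm{x-y}\ll d(x,y)\ll\norm{x-y}^{1/s}.$$
Gromov \cite{Gromov} asked how far the exponent $1/s$ can be improved by a continuous change of coordinates. For $p\in M$, let $\alpha(M,p)$ be the supremum of the $\alpha$ for which a neighborhood of $p$ in $(M,d)$ is the image of an open subset of $\R^N$ under an $\alpha$-H\"older homeomorphism.

Whether $\alpha(M,p)=1/s$ is usually asked for the Heisenberg group, see \cite[Question 3]{Pansu}. Our first theorem answers the question for arbitrary vector fields.

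\begin{thm}[Strict lower bound]
\label{thm:lower}
Let $s\geq 2$, let $C\subset M$ be compact, and let $0<\gamma<1$. There are $\alpha>1/s$ and a compactly supported homeomorphism $\Phi$ of $M$ such that
$$\norm{x-y}^{1/\gamma}\ll d(\Phi(x),\Phi(y))\ll\norm{x-y}^{\alpha}\quad\text{for }x,y\in C.$$
In particular, $\alpha(M,p)>1/s$ for every $p\in M$.
\end{thm}

We assume no group structure, lattice or dilations. The tangent cones, and even the rank of the distribution, may change from point to point. After shrinking $M$, one may take $s$ to be the step at $p$.

\subsection{Definitions: Carnot groups and weights}
\label{sec:definitions}
For upper bounds we turn to homogeneous examples. A \emph{Carnot group} $G$ is a simply connected nilpotent Lie group whose Lie algebra has a grading $\g=V_1\oplus\cdots\oplus V_s$ generated by $V_1$. Its distance is defined by a basis of $V_1$, and we write $\alpha(G)$ for $\alpha(G,p)$.

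\begin{defi}[Cohomological bound]
A left-invariant $1$-form has \emph{weight} $j$ if it vanishes on $V_i$ for all $i\neq j$, and weights add under wedge products. This grades the cohomology $H^k(\g)$. Let $\mu_k$ be the least weight that occurs in $H^k(\g)$, and put
$$\alpha_{\mathrm{coh}}(G)=\min_{1\leq k\leq N}k/\mu_k.$$
\end{defi}

Combining ideas of Gromov and Rumin \cite{Rumin}, Pansu \cite{Pansu} proved that $\alpha(G)\leq\alpha_{\mathrm{coh}}(G)$, and observed that this contains the upper bounds known before.

\begin{defi}[Quaternionic and octonionic Heisenberg groups]
A step-two group is of \emph{Heisenberg type} if $V_1$ and $V_2$ have inner products for which the operators given by $\langle J_zx,y\rangle=\langle z,[x,y]\rangle$ satisfy $J_z^2=-\langle z,z\rangle$. The group $\HQ^n$ is the example with
$$V_1=\Quat^n,\qquad V_2=\Im\Quat,\qquad [x,y]=\Im\textstyle\sum_l\overline{x_l}\,y_l.$$
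The group $\HO$ is defined in the same way with $V_1=\mathbb O$ and $V_2=\Im\mathbb O$. These groups are the punctured boundaries of the quaternionic and octonionic hyperbolic spaces.
\end{defi}

\subsection{Complex subalgebras and H\"older equivalence}
Our second theorem shows that the cohomological bound is not the H\"older exponent of any of these boundaries.

\begin{thm}[Quaternionic and octonionic upper bounds]
\label{thm:rankone}
For all $n\geq 1$,
$$\alpha(\HQ^n)\leq\frac{2n+3}{2n+6}<\frac{n+1}{n+2}=\alpha_{\mathrm{coh}}(\HQ^n),\qquad \alpha(\HO)\leq\frac58<\frac{13}{20}=\alpha_{\mathrm{coh}}(\HO).$$
\end{thm}

We deduce it from an obstruction that is available in every Carnot group.

\begin{thm}[Complex subalgebra bound]
\label{thm:subalgebra}
Let $G$ be a Carnot group, and let $\w=\w_1\oplus\cdots\oplus\w_s$ be a proper graded complex subalgebra of $\g\otimes\C$. Let $k_j$ be the complex codimension of $\w_j$ in $V_j\otimes\C$. Then
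$$\alpha(G)\leq\frac{k_1+k_2+\cdots+k_s}{k_1+2k_2+\cdots+sk_s}.$$
\end{thm}

For the nilradical of any parabolic subalgebra, Theorem \ref{thm:subalgebra} allows one to replace the least weight $\mu_k$ in Pansu's bound by the \emph{greatest} weight in $H^k(\g)$, see Corollary \ref{cor:parabolic}. The proof also covers a class of manifolds with no homogeneity.

\begin{thm}[CR bound]
\label{thm:CR}
Let $M\subset\C^{\nu+m}$ be a smooth real submanifold of codimension $m$ with $TM+iTM=\C^{\nu+m}$. Suppose that $TM\cap iTM$ is bracket generating, and give $M$ the resulting Carnot--Carath\'eodory distance. Then $\alpha(M,p)\leq(\nu+m)/(\nu+2m)$ for every $p\in M$.
\end{thm}

\subsection{Other approaches}
Wenger and Young \cite{WY} constructed nontrivial H\"older maps into the first Heisenberg group with any exponent below $2/3$, but their maps are not homeomorphisms. Schikorra \cite{Schikorra} recently constructed embeddings of $(n+1)$-balls, with exponent above $1/2$, into higher Heisenberg groups of dimension $2n+1$. Our construction uses spirals in the manner of Nash \cite{Nash}, together with the scaling theory of Nagel, Stein and Wainger \cite{NSW}. We keep the spirals small enough that each step is a diffeomorphism, and ask only for a small gain at each scale.

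When $\w$ is the complexification of a real subalgebra, Theorem \ref{thm:subalgebra} is in essence Gromov's argument with a family of transversals, here the cosets of a subgroup. Real subalgebras do not suffice for $\HQ^n$, see Remark \ref{rem:real}. For complex $\w$ there are no cosets in $G$, and we use instead the Gaussian kernel from the approximation theorem of Baouendi and Treves \cite{BT}.

The vanishing of forms of high weight along H\"older maps is known, see Balogh--Kozhevnikov--Pansu \cite{BKP} and, for Heisenberg groups, Haj{\l}asz--Mirra--Schikorra \cite{HMS}. We prove the version that we need with the center of mass of Buser and Karcher \cite{BK}, which Kleiner, M\"uller and Xie \cite{KMX} used to mollify Sobolev maps.

\begin{remark}
The bound $\alpha(\HQ^n)\leq(4n+1)/(4n+4)$ is recorded in \cite[Example 9]{BKP}, and for $n=1$ it agrees with ours. However, it is derived there from the equality $\mu_{4n+1}=4n+4$, which requires $n\geq2$. For $n=1$ one has $\mu_5=7$, see \S\ref{sec:Kostant}.
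\end{remark}

\subsection{Questions}
Our results decide whether the classical estimates are sharp, but they do not give the exact exponents. In particular, the gain in Theorem \ref{thm:lower} is small and not explicit.

\begin{question}
Is $\alpha(\HQ^n)=(2n+3)/(2n+6)$?
\end{question}

The bound of Theorem \ref{thm:subalgebra} is the same for all real forms of a complex Lie algebra.

\begin{question}
Does $\alpha(G)$ depend only on the graded algebra $\g\otimes\C$?
\end{question}

\subsection{Structure of the paper}
Theorem \ref{thm:lower} is proved in \S\ref{sec:lower}. Theorems \ref{thm:subalgebra} and \ref{thm:CR} are proved in \S\ref{sec:upper}, which does not depend on \S\ref{sec:lower}. In \S\ref{sec:examples} we find the subalgebras and weights needed for Theorem \ref{thm:rankone}.

\subsection{Asymptotic notations}
We write $A\ll B$ or $A=O(B)$ when $\norm A$ is at most a constant multiple of $B$, and $A\asymp B$ when $A\ll B\ll A$. The constants never depend on the points under consideration or on the scale parameters $a$ and $t$.

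\section{H\"older homeomorphisms for H\"ormander vector fields}
\label{sec:lower}
Here we prove Theorem \ref{thm:lower}. At scale $a$, the distance $d/a$ is modeled by a Riemannian norm $\norm\cdot_a$, and the identity map from $\norm\cdot_{Ka}$ to $\norm\cdot_{a/K}$ is $K^{2s}$-Lipschitz. We will find a diffeomorphism that improves on $K^{2s}$ by a fixed factor, and then compose such diffeomorphisms over all scales.

Fix compact sets $C\subset C_0\subset C_1\subset C_2$, each contained in the interior of the next.

\subsection{Scaled metrics}
Let $\f=\f_1\oplus\cdots\oplus\f_s$ be the free $s$-step nilpotent Lie algebra on $r$ generators, and let $\f'=\f_1\oplus\cdots\oplus\f_{s-1}$. We write $u_l$ for the component of $u\in\f$ in $\f_l$. Choose a basis of $\f_s$ of the form
$$e_j=[x_j,y_j],\qquad x_j\in\f_1,\quad y_j\in\f_{s-1}.$$
Give $\f$ an inner product for which the layers are orthogonal, the generators are orthonormal, and the $e_j$ are orthonormal.

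An element $u\in\f_l$ is a Lie polynomial of degree $l$, and evaluating it on $X_1,\ldots,X_r$ gives a vector field $X_u$. For $a>0$, $u\in\f$ and $\xi\in T_pM$, set
$$W_u=\sum_{l=1}^sa^lX_{u_l},\qquad\norm\xi_a=\min\{\norm u: W_u(p)=\xi\}.$$
This is a smooth Riemannian norm. Let $d_a$ be its distance. Directly from the definition,
\begin{equation}
\label{eq:scaling}
d_a\leq d/a,\qquad K\norm\xi_a\leq\norm\xi_{a/K}\leq K^s\norm\xi_a\quad\text{for }K\geq1.
\end{equation}

We use two results of Nagel, Stein and Wainger \cite{NSW}. For the second in this form, see also \cite{Street,TW}. Neither requires equiregularity.

\begin{prop}[Nagel--Stein--Wainger]
\label{prop:NSW}
The following hold uniformly for $p\in C_2$ and all sufficiently small $a$.
\begin{enumerate}
\item If $d_a(p,p')\leq1$, then $d(p,p')\ll a$.
\item There is a chart centered at $p$, with image the unit ball of $\R^N$, in which the fields $W_u$, $\norm u\leq1$, are bounded in $C^k$ for every $k$, and $\norm\cdot_a$ is comparable to the Euclidean norm.
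\end{enumerate}
\end{prop}

Call a family of functions depending on $a$ \emph{tame} if the functions are supported in $C_2$ and are bounded in every $C^k$ in these charts, uniformly in $a$. For a function $u:M\to\f$, we let $W_u$ denote the field $p\mapsto W_{u(p)}(p)$. If $u,u'$ are tame, then
\begin{equation}
\label{eq:bracket}
[W_u,W_{u'}]=W_{u''}+aW_{u'''},\qquad u''=[u,u']+W_uu'-W_{u'}u,
\end{equation}
with $u'''$ tame and bilinear in $u,u'$. The same holds if one of $u,u'$ is constant. Indeed, the Leibniz rule gives $W_{u''}$ together with terms containing $a^lX$, where $X$ is a bracket of length $l>s$. Such an $X$ is a combination, with fixed smooth coefficients, of brackets of length at most $s$, so a factor of $a$ is left over.

\subsection{Spirals}
Let $u:M\to\f'$ and $h:M\to\f_s$ be functions. For a constant $v\in\f_s$, write $Z=W_v$ and define the $\f_s$-valued function
$$Bv=Zh-\tfrac12[u,Zu]_s.$$
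This will be the second-order effect of a flow on the top layer. We first arrange that it is contracting wherever $Z$ is not small.

\begin{lemma}
\label{lemma:spirals}
There are tame $u$ and $h$ such that, for all small $a$ and all $v\in\f_s$ with $\norm v\leq1$,
$$\langle Bv,v\rangle\leq-\norm Z_a^2+\tfrac18\quad\text{on }C_1.$$
\end{lemma}

\begin{proof}
Let $\rho>0$ be small and independent of $a$, and let $\{p_i\}$ be a maximal $\rho$-separated subset of $(C_1,d_a)$. The charts of Proposition \ref{prop:NSW} provide uniformly tame functions $\chi_i$, supported within $d_a$-distance $O(\rho)$ of $p_i$, with $\sum\chi_i^2=1$ on $C_1$. By a volume count in the charts, each support meets a bounded number of the others. So we can color the indices with a bounded number of colors in such a way that supports of the same color are disjoint.

In the chart at $p_i$, let $\phi_{ij}$ be the linear function whose differential at $p_i$ is $\langle\,\cdot\,,W_{e_j}\rangle_a$. On the support of $\chi_i$ we have $Z\phi_{ij}=\langle Z,W_{e_j}\rangle_a+O(\rho)$. Hence
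\begin{equation}
\label{eq:phases}
\sum_{i,j}\chi_i^2\,(Z\phi_{ij})\,\langle e_j,v\rangle=\norm Z_a^2+O(\rho)\quad\text{on }C_1.
\end{equation}
Fix $\rho$ so that the error is at most $1/16$.

Number the pairs $(\text{color},j)$ by $l=1,2,\ldots$. Let $T>1$, and for the $l$th pair put
$$u^{(l)}=\sqrt{2T^{-l}}\sum_i\chi_i\left(\cos(T^l\phi_{ij})\,x_j+\sin(T^l\phi_{ij})\,y_j\right),$$
where $i$ runs over the indices of the given color. The supports in this sum are disjoint, and the terms with $Z\chi_i$ cancel in the following bracket, so that
$$\tfrac12[u^{(l)},Zu^{(l)}]=\sum_i\chi_i^2\,(Z\phi_{ij})\,e_j.$$
For $l<l'$ we have the identity
$$[u^{(l)},Zu^{(l')}]+[u^{(l')},Zu^{(l)}]=Z[u^{(l)},u^{(l')}]+2[u^{(l')},Zu^{(l)}],$$
whose last term is $O(T^{-l'/2}T^{l/2})=O(T^{-1/2})$. Now set
$$u=\sum_lu^{(l)},\qquad h=\frac12\sum_{l<l'}[u^{(l)},u^{(l')}]_s.$$
Then
$$Bv=-\sum_{i,j}\chi_i^2\,(Z\phi_{ij})\,e_j+O(T^{-1/2}).$$
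Fix $T$, independently of $a$, so that this error is at most $1/16$. The functions $u$ and $h$ are then tame, and \eqref{eq:phases} gives the lemma.
\end{proof}

\subsection{The gain at one scale}

\begin{lemma}
\label{lemma:step}
There are $c\in(0,1)$ and $K_0$ such that, for all small $a$, there is a diffeomorphism $\Psi_a$ supported in $C_2$ with the following properties.
\begin{enumerate}
\item Both $\Psi_a$ and $\Psi_a^{-1}$ are $2$-Lipschitz for $d_a$, and $d_a(p,\Psi_a(p))\leq1$ for all $p$.
\item If $K\geq K_0$, $\Psi_a(p)\in C_1$ and $\xi\in T_pM$, then
$$\norm{D\Psi_a\,\xi}_{a/K}\leq(1-c)K^{2s}\norm\xi_{Ka}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take $u,h$ from Lemma \ref{lemma:spirals}, and let $\Psi=\Psi_a$ be the time-one map of
$$V=\delta W_u+\delta^2W_h,$$
where $\delta>0$ is small. Implicit constants in this proof are independent of $\delta$ and $K$. In the charts, $V$ is $O(\delta)$ in every $C^k$, which gives (1) for small $\delta$.

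Let $v\in\f_s$ with $\norm v\leq1$, and let $Z=W_v$. Taylor's formula in the time variable gives
$$\Psi_*Z=Z-[V,Z]+\tfrac12[V,[V,Z]]+O(\delta^3),$$
where errors are measured in $\norm\cdot_a$. Since $v$ is central in $\f$, formula \eqref{eq:bracket} gives
\begin{align*}
[V,Z]&=-\delta W_{Zu}-\delta^2W_{Zh}+O(a),\\
[V,[V,Z]]&=-\delta^2\,W_{[u,Zu]+W_uZu-W_{Zu}u}+O(\delta^3+a).
\end{align*}
All derivatives of $u$ take values in $\f'$. Collecting the terms in $\f_s$, we obtain
\begin{equation}
\label{eq:push}
\Psi_*Z=W_{v+\delta^2Bv}+W_{u'}+O(\delta^3+a),
\end{equation}
where $u'$ is a bounded function with values in $\f'$.

Now suppose that $p'=\Psi(p)\in C_1$ and $\norm\xi_{Ka}\leq1$. By the definition of $\norm\cdot_{Ka}$, we can write $K^{-s}\xi=Z(p)+\xi'$, with $Z$ as above and $\norm{\xi'}_a\leq1/K$. By \eqref{eq:scaling} we have $\norm{D\Psi\,\xi'}_{a/K}\leq2K^{s-1}$. Since $u'$ has no component in $\f_s$, we also have $\norm{W_{u'}}_{a/K}\ll K^{s-1}$. Applying \eqref{eq:scaling} to the other two terms of \eqref{eq:push}, we find
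\begin{equation}
\label{eq:mainestimate}
K^{-2s}\norm{D\Psi\,\xi}_{a/K}\leq\norm{W_{v+\delta^2Bv}(p')}_a+O(\delta^3+a+K^{-1}).
\end{equation}

If $\norm{Z(p')}_a\leq1/2$, the first term on the right is at most $1/2+O(\delta^2)$. Otherwise, Lemma \ref{lemma:spirals} gives $\langle Bv,v\rangle\leq-1/8$ at $p'$, and that term is at most
$$\norm{v+\delta^2Bv}\leq\left(1-\delta^2/4+O(\delta^4)\right)^{1/2}\leq1-\delta^2/8+O(\delta^4).$$
We fix a sufficiently small $\delta$, and then require $a$ and $K^{-1}$ to be at most $\delta^3$. In both cases, the right side of \eqref{eq:mainestimate} is at most $1-\delta^2/16$.
\end{proof}

\subsection{Lower bound for $\alpha(M,p)$: composing the scales}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Fix $K\geq\max(K_0,2)$ so large that $2K^{-2}\leq K^{-2\gamma}$ and $L:=(1-c)K^{2s}>1$. Put
$$\alpha=\frac{\log K^2}{\log L}>\frac1s.$$
For a small $a_0$, let $a_q=a_0K^{-2q}$, and define
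$$\Phi_0=\mathrm{id},\qquad\Phi_{q+1}=\Psi_{a_q/K}\circ\Phi_q.$$
Lemma \ref{lemma:step}(1) and Proposition \ref{prop:NSW}(1) give $d(\Phi_{q+1}(x),\Phi_q(x))\ll a_q$. So the maps $\Phi_q$ converge uniformly to a continuous map $\Phi$, and
\begin{equation}
\label{eq:tail}
d(\Phi(x),\Phi_q(x))\ll a_q.
\end{equation}
The constants so far do not depend on $a_0$. We may therefore fix $a_0$ so that $\Phi_q(C_0)\subset C_1$ for all $q$. From now on constants may depend on $a_0$ and $K$, and $d_{a_0}(x,y)\asymp\norm{x-y}$ on $C$.

For the upper estimate, it suffices to treat distinct nearby points $x,y\in C$. These are joined by a minimizing $d_{a_0}$-geodesic in $C_0$. Applying Lemma \ref{lemma:step}(2) $q$ times along it gives
$$d_{a_q}(\Phi_q(x),\Phi_q(y))\leq L^qd_{a_0}(x,y).$$
Take the largest $q$ for which the right side is at most $1$. By Proposition \ref{prop:NSW}(1) and \eqref{eq:tail},
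$$d(\Phi(x),\Phi(y))\ll a_q\ll L^{-\alpha q}\ll\norm{x-y}^\alpha.$$

For the lower estimate, \eqref{eq:scaling} and Lemma \ref{lemma:step}(1) show that $\Psi_{a_q/K}^{-1}$ is $2K^{-2}$-Lipschitz from $d_{a_{q+1}}$ to $d_{a_q}$. Thus, for all $x,y\in M$ and all $q$,
$$d_{a_0}(x,y)\leq K^{-2\gamma q}\,d_{a_q}(\Phi_q(x),\Phi_q(y))\ll a_q^\gamma\left(1+\frac{d(\Phi(x),\Phi(y))}{a_q}\right).$$
Letting $q\to\infty$ shows that $\Phi(x)=\Phi(y)$ implies $x=y$. For distinct $x,y\in C$, choosing $q$ with $a_q\asymp d(\Phi(x),\Phi(y))$ gives $\norm{x-y}\ll d(\Phi(x),\Phi(y))^\gamma$.

Finally, every $\Phi_q$ maps the compact set $C_2$ onto itself and fixes its complement, so the same is true of $\Phi$. Being a proper continuous bijection, $\Phi$ is a homeomorphism.
\end{proof}

\section{Complex subalgebras and holomorphic forms}
\label{sec:upper}
We now prove Theorem \ref{thm:subalgebra}. Put $k=\sum k_j$ and $w=\sum jk_j$. The annihilator of $\w$ has a basis $\sigma_1,\ldots,\sigma_k$ of complex left-invariant $1$-forms, of which $k_j$ have weight $j$. The form
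$$\sigma=\sigma_1\wedge\cdots\wedge\sigma_k$$
has weight $w$. We will see that a homeomorphism of exponent greater than $k/w$ forces a maximum principle for closed multiples of $\sigma$, and that Gaussians violate this principle.

\subsection{Mollifying H\"older maps}

\begin{lemma}
\label{lemma:mollify}
Let $f:\R^k\to G$ be $\alpha$-H\"older. There is a smooth map $F:\R^k\times(0,\infty)\to G$ such that, at each point $(x,t)$,
$$d(F(x,t),f(x))\ll t^\alpha\qquad\text{and}\qquad\norm{F^*\sigma}\ll t^{\alpha w-k}.$$
\end{lemma}

\begin{proof}
Let $\pi$ be a compactly supported probability measure on $G$. Its center of mass is the solution $b\in G$ of
$$\int\log(b^{-1}g)\,d\pi(g)=0.$$
In exponential coordinates, the $V_j$-component of $\log(b^{-1}g)$ is $g_j-b_j$ plus a polynomial in the lower components of $b$ and $g$. Solving one layer at a time, we see that $b$ exists, is unique, and is a polynomial in finitely many moments of $\pi$. By uniqueness, taking the center of mass commutes with left translations and with the dilations $\delta_\lambda$.

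Let $\kappa$ be a smooth probability density supported in the unit ball of $\R^k$. Define $F(x,t)$ to be the center of mass of the image under $f$ of the measure $t^{-k}\kappa((x-y)/t)\,dy$. The moments of this image are smooth in $(x,t)$, so $F$ is smooth.

Fix $(x,t)$, and consider the rescaled map
$$\tilde f(y)=\delta_{t^{-\alpha}}\left(f(x)^{-1}f(x+ty)\right).$$
It is bounded on the ball of radius $2$, independently of $(x,t)$. Its mollification $\tilde F$ therefore has bounded value and bounded first derivatives at $(0,1)$. By equivariance,
$$F(x+ty,t\tau)=f(x)\,\delta_{t^\alpha}\tilde F(y,\tau).$$
This gives the first estimate. It also gives $\norm{F^*\theta}\ll t^{\alpha j-1}$ for each left-invariant $1$-form $\theta$ of weight $j$. Multiplying these bounds for $\sigma_1,\ldots,\sigma_k$ gives the second estimate.
\end{proof}

\subsection{A maximum principle}
Let $D$ be the closed unit ball of $\R^k$.

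\begin{lemma}
\label{lemma:maximum}
Let $\Phi$ be an $\alpha$-H\"older homeomorphism from an open set $U\subset\R^N$ onto an open set $\Omega\subset G$, where $\alpha>k/w$. Let $\iota:D\to\Omega$ be smooth, and let $\Omega'\subset\Omega$ be an open set containing $\iota(\partial D)$. There are a compact set $S\subset\Omega'$ and a constant $A$ such that
$$\norm{\int_D\iota^*(\varphi\sigma)}\leq A\sup_S\norm\varphi$$
for every smooth $\varphi:\Omega\to\C$ for which $\varphi\sigma$ is closed.
\end{lemma}

\begin{proof}
Approximate $\Phi^{-1}\circ\iota$ uniformly by a Lipschitz map $g:D\to U$, and extend $g$ to $\R^k$ by radial retraction. Then $f=\Phi\circ g$ is $\alpha$-H\"older, and on $D$ it is as close to $\iota$ as we like. Let $F$ be given by Lemma \ref{lemma:mollify}. For a small $t_0$, let $E:D\times[0,1]\to G$ be the straight homotopy, in exponential coordinates, from $\iota$ to $F(\cdot,t_0)$.

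We choose $g$ and $t_0$ so that $E(D\times[0,1])$ and $F(D\times(0,t_0])$ lie in a compact subset of $\Omega$, while $E(\partial D\times[0,1])$ and $F(\partial D\times(0,t_0])$ lie in a compact set $S\subset\Omega'$. These choices do not involve $\varphi$.

Let $\eta=\varphi\sigma$ be closed. For $0<t<t_0$, Stokes' theorem gives
$$\norm{\int_D\iota^*\eta}\leq\norm{\int_{\partial D\times[0,1]}E^*\eta}+\norm{\int_{\partial D\times[t,t_0]}F^*\eta}+\norm{\int_{D\times\{t\}}F^*\eta}.$$
Since $\alpha w>k$, the form $F^*\sigma$ is bounded on $D\times(0,t_0]$. So the first two terms on the right are $O(\sup_S\norm\varphi)$, with a constant independent of $\varphi$ and $t$. For fixed $\varphi$, the last term is $O(t^{\alpha w-k})$, and it disappears as $t\to0$.
\end{proof}

\subsection{Upper bound for $\alpha(G)$: a Gaussian argument}

\begin{proof}[Proof of Theorem \ref{thm:subalgebra}]
Suppose that $\Phi:U\to\Omega$ is an $\alpha$-H\"older homeomorphism with $\alpha>k/w$. After translating and restricting $\Phi$, we may assume that $\Omega$ is a small neighborhood of the identity.

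Let $G_\C\supset G$ be the simply connected group with Lie algebra $\g\otimes\C$. The coset space $G_\C/\exp\w$ is a complex manifold of dimension $k$. Take holomorphic coordinates centered at the identity coset, and pull them back to a map
$$\zeta=(\zeta_1,\ldots,\zeta_k):\Omega\to\C^k.$$
Each $\zeta_i$ is annihilated by the complex left-invariant vector fields from $\w$. Hence $d\zeta_i$ is a combination of $\sigma_1,\ldots,\sigma_k$, and $d\zeta_1\wedge\cdots\wedge d\zeta_k=\varphi_0\sigma$ for a smooth function $\varphi_0$. Write $\zeta\cdot\zeta=\sum\zeta_i^2$, and for $\lambda>0$ set
$$\varphi_\lambda=\lambda^{k/2}e^{-\lambda\,\zeta\cdot\zeta}\varphi_0.$$
The form $\varphi_\lambda\sigma$ is closed, since it is the pullback of a holomorphic $k$-form on $\C^k$.

As $\g$ spans $\g\otimes\C$ over $\C$, there are real vectors $Y_1,\ldots,Y_k\in\g$ that project to a complex basis of $(\g\otimes\C)/\w$. After a complex linear change of the coordinates $\zeta$, we have $d\zeta_i(Y_j)=\delta_{ij}$ at the identity. Put
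$$\iota(y)=\exp\Big(\epsilon\sum_jy_jY_j\Big),\qquad y\in D.$$
Then $\zeta(\iota(y))=\epsilon y+O(\epsilon^2\norm y^2)$. We fix $\epsilon$ so small that $\iota(D)\subset\Omega$ and
\begin{equation}
\label{eq:positive}
\Re(\zeta\cdot\zeta)(\iota(y))\geq\tfrac12\epsilon^2\norm y^2\quad\text{for }y\in D.
\end{equation}

In the integral of $\iota^*(\varphi_\lambda\sigma)$ over $D$, substitute $y'=\epsilon\sqrt\lambda\,y$. As $\lambda\to\infty$, the new integrand tends pointwise to $e^{-\norm{y'}^2}$, and by \eqref{eq:positive} it is $O(e^{-\norm{y'}^2/2})$. By dominated convergence,
$$\int_D\iota^*(\varphi_\lambda\sigma)\longrightarrow\pi^{k/2}.$$
On the other hand, $\iota(\partial D)$ lies in the open set $\Omega'=\{\Re(\zeta\cdot\zeta)>0\}$, and $\varphi_\lambda\to0$ uniformly on compact subsets of $\Omega'$. This contradicts Lemma \ref{lemma:maximum}.
\end{proof}

\subsection{CR manifolds}

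\begin{proof}[Proof of Theorem \ref{thm:CR}]
Put $k=\nu+m$ and $w=\nu+2m$, and let $\sigma$ be the standard holomorphic volume form on $\C^k$. The horizontal space $H_p=T_pM\cap iT_pM$ is a complex subspace of dimension $\nu$. Along a short horizontal curve of length $\ell$ issuing from $p$, the horizontal spaces stay within $O(\ell)$ of $H_p$. Hence, locally uniformly on $M$,
\begin{equation}
\label{eq:box}
\norm{p'-p}\ll d(p,p'),\qquad\operatorname{dist}(p'-p,H_p)\ll d(p,p')^2.
\end{equation}

Let $f:\R^k\to M$ be $\alpha$-H\"older with compact image, and let $F(\cdot,t)$ be its ordinary mollification at scale $t$ as a map to $\C^k$. At a given $(x,t)$, use unitary coordinates whose first $\nu$ axes span $H_{f(x)}$. This changes $\sigma$ only by a factor of modulus one. By \eqref{eq:box}, the first $\nu$ components of $DF$ are $O(t^{\alpha-1})$ and the last $m$ are $O(t^{2\alpha-1})$. Thus $\norm{F^*\sigma}\ll t^{\alpha w-k}$.

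Suppose that a neighborhood $\Omega$ of $p$ has an $\alpha$-H\"older parametrization with $\alpha>k/w$. With this $F$, and with the homotopies taken in $\C^k$, the proof of Lemma \ref{lemma:maximum} applies to any smooth $\iota:D\to\Omega$, any open $\Omega'\subset\C^k$ containing $\iota(\partial D)$, and all entire functions $\varphi$.

The space $T_pM$ contains a complex basis of $\C^k$. Let $\zeta$ be the corresponding affine coordinates centered at $p$. There is then a smooth $\iota:D\to\Omega$ with $\zeta(\iota(y))=\epsilon y+O(\epsilon^2\norm y^2)$, and the functions $\lambda^{k/2}e^{-\lambda\,\zeta\cdot\zeta}$ give the same contradiction as before.
\end{proof}

\section{Quaternionic and octonionic Heisenberg groups}
\label{sec:examples}
It remains to prove Theorem \ref{thm:rankone}. We obtain its upper bounds in \S\ref{sec:quaternionic} and \S\ref{sec:Htype}, and compute $\alpha_{\mathrm{coh}}$ in \S\ref{sec:Kostant}.

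\subsection{Upper bound for $\alpha(\HQ^n)$}
\label{sec:quaternionic}
Let $J$ be left multiplication by a unit imaginary quaternion on $V_1=\Quat^n$. Then $J^2=-1$ and $[Jx,Jy]=[x,y]$. Let $\w\subset V_1\otimes\C$ be the $(-i)$-eigenspace of $J$, which has dimension $2n$. For $x,y\in\w$ we have $[x,y]=[Jx,Jy]=-[x,y]$, so $\w$ is an abelian subalgebra. Theorem \ref{thm:subalgebra}, with $k_1=2n$ and $k_2=3$, gives
$$\alpha(\HQ^n)\leq\frac{2n+3}{2n+6}.$$
In exponential coordinates $(x,z)$, one may take $\zeta=(x,\,z-\frac i4[x,Jx])$ here. This map realizes $\HQ^n$ as a quadric in $\C^{2n}\times\C^3$.

\begin{remark}
\label{rem:real}
Consider a real graded subalgebra with layers of dimensions $n_1$ and $n_2$. If $n_2=0$, then $n_1\leq n$. If $n_2=1$ or $2$, then the first layer is isotropic for a symplectic form, so $n_1\leq2n$. If $n_2=3$, the resulting bound is $1$. In every case, the bound given by Theorem \ref{thm:subalgebra} is at least $(n+1)/(n+2)$.
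\end{remark}

\subsection{Upper bound for $\alpha(\HO)$}
\label{sec:Htype}

\begin{cor}
If $G$ is of Heisenberg type, with $\dim V_1=2\nu$ and $\dim V_2=m\geq2$, then $\alpha(G)\leq(\nu+m-1)/(\nu+2m-2)$. In particular, $\alpha(\HO)\leq5/8$.
\end{cor}

\begin{proof}
Extend the inner products and the operators $J_z$ complex bilinearly, so that $J_zJ_{z'}+J_{z'}J_z=-2\langle z,z'\rangle$. Choose $z\neq0$ in $V_2\otimes\C$ with $\langle z,z\rangle=0$. Then $J_z^2=0$, while $J_zJ_{\bar z}+J_{\bar z}J_z$ is invertible. So the image $\w_1$ of $J_z$ has dimension exactly $\nu$. For all $x,y,z'$,
$$\langle z',[J_zx,J_zy]\rangle=-\langle J_zJ_{z'}J_zx,y\rangle=2\langle z,z'\rangle\langle J_zx,y\rangle.$$
Thus $[\w_1,\w_1]\subset\C z$, and $\w=\w_1\oplus\C z$ is a subalgebra with $k_1=\nu$ and $k_2=m-1$. For $\HO$ we have $\nu=4$ and $m=7$.
\end{proof}

\subsection{Parabolic nilradicals and the cohomological bound}
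\label{sec:Kostant}
Suppose that $\g\otimes\C$ is the nilradical of a standard parabolic subalgebra of a complex semisimple Lie algebra, with grading element $H$. Let $\Delta$ be the set of roots of $\g\otimes\C$, and let $\varrho$ be half the sum of all positive roots. For an element $\tau$ of the Weyl group, put
$$\Delta_\tau=\{\beta>0:\langle\tau\varrho,\beta\rangle<0\}.$$
By Kostant's theorem \cite{Kostant}, the weights occurring in $H^k(\g)$ are exactly the numbers
$$\sum_{\beta\in\Delta_\tau}\beta(H)=(\varrho-\tau\varrho)(H),\qquad\text{where }\Delta_\tau\subset\Delta\text{ and }\#\Delta_\tau=k.$$

\begin{cor}
\label{cor:parabolic}
For such a group, $\alpha(G)\leq k/w$ for every $k\geq1$ and every weight $w$ that occurs in $H^k(\g)$.
\end{cor}

\begin{proof}
Let $\tau$ correspond to $(k,w)$. The root spaces with $\beta\in\Delta$ and $\langle\tau\varrho,\beta\rangle>0$ span a graded subalgebra, and the remaining roots of $\Delta$ are those of $\Delta_\tau$. Apply Theorem \ref{thm:subalgebra}.
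\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rankone}]
Only the values of $\alpha_{\mathrm{coh}}$ are left to check.

For $\HQ^n$, the root system is $C_{n+2}$, with $\varrho=(n+2,\ldots,1)$ and $H=(1,1,0,\ldots,0)$. An element $\tau$ with $\Delta_\tau\subset\Delta$ is determined by the first two coordinates $b>b'$ of $\tau\varrho$. These may be any nonzero integers with distinct absolute values at most $n+2$. The weight is $2n+3-b-b'$. The roots with $\beta(H)=2$ are $2\varepsilon_1$, $2\varepsilon_2$ and $\varepsilon_1+\varepsilon_2$, so the weight exceeds the degree $k$ by the number of negative entries among $b$, $b'$ and $b+b'$. This gives:
$$\begin{array}{c|cccc}
\text{weight}&k&k+1&k+2&k+3\\\hline
\text{range of }k&[0,2n]&[n+1,2n+1]&[2n+2,3n+2]&[2n+3,4n+3]
\end{array}$$
The minimum of $k/\mu_k$ is attained at $k=2n+2$ and at $k=3n+3$, and equals $(n+1)/(n+2)$. It exceeds $(2n+3)/(2n+6)$, because $(n+1)(2n+6)-(n+2)(2n+3)=n$.

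For $\HO$, the root system is $F_4$, and $H$ is the highest root of the dual system. The relevant $\tau$ correspond to the $24$ long roots $\tau^{-1}H$ of that system, and the weight is $11$ minus the height of the root. The positive long roots give the degrees up to $7$:
$$\begin{array}{c|cccccccc}
k&0&1&2&3&4&5&6&7\\\hline
\text{weights}&0&1&2&4&5,6&6,7&8,9&10,10
\end{array}$$
Poincar\'e duality, $(k,w)\mapsto(15-k,22-w)$, gives the remaining degrees. Thus $\mu_8,\ldots,\mu_{15}$ are $12,13,15,16,18,20,21,22$, and the minimum of $k/\mu_k$ is $13/20$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKP} Z.~Balogh, A.~Kozhevnikov, and P.~Pansu, \emph{H\"older maps from Euclidean spaces to Carnot groups}, arXiv:2508.16180.

\bibitem{BT} M.~S. Baouendi and F.~Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. \textbf{113} (1981), 387--421.

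\bibitem{BK} P.~Buser and H.~Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque \textbf{81} (1981).

\bibitem{Gromov} M.~Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, Sub-Riemannian geometry, Progr. Math., vol. 144, Birkh\"auser, 1996, pp.~79--323.

\bibitem{HMS} P.~Haj{\l}asz, J.~Mirra, and A.~Schikorra, \emph{H\"older continuous mappings, differential forms and the Heisenberg groups}, arXiv:2503.11506.

\bibitem{KMX} B.~Kleiner, S.~M\"uller, and X.~Xie, \emph{Pansu pullback and rigidity of mappings between Carnot groups}, preprint, 2020.

\bibitem{Kostant} B.~Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961), 329--387.

\bibitem{NSW} A.~Nagel, E.~M. Stein, and S.~Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem{Nash} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

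\bibitem{Pansu} P.~Pansu, \emph{Submanifolds and differential forms on Carnot manifolds, after M.~Gromov and M.~Rumin}, arXiv:1604.06333.

\bibitem{Rumin} M.~Rumin, \emph{Differential geometry on C-C spaces and application to the Novikov--Shubin numbers of nilpotent Lie groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999), 985--990.

\bibitem{Schikorra} A.~Schikorra, \emph{H\"older maps under Pfaffian constraints}, arXiv:2607.03667.

\bibitem{Street} B.~Street, \emph{Multi-parameter Carnot--Carath\'eodory balls and the theorem of Frobenius}, Rev. Mat. Iberoam. \textbf{27} (2011), 645--732.

\bibitem{TW} T.~Tao and J.~Wright, \emph{$L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. \textbf{16} (2003), 605--638.

\bibitem{WY} S.~Wenger and R.~Young, \emph{Constructing H\"older maps to Carnot groups}, arXiv:1810.02700.

\end{thebibliography}

\end{document}
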